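\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calN}{\mathcal N}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A power saving in Clifford's theorem by counting geodesic arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
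We prove that on a very general curve of genus $g$ a semistable bundle of rank $n$ and slope $\theta(g-1)$, with $0\leq\theta\leq 1$, has at most $c\,n\,g^{\theta}$ independent sections. The constant $c$ is absolute, and in particular does not depend on the rank. For each fixed $0<\theta<1$ this improves the bounds of Clifford type, including that of Feyzbakhsh and Li, by the factor $g^{1-\theta}$. It follows from an inequality, valid on every curve, between the number of sections and the mean square of the number of short geodesic arcs joining two points.
\end{abstract}

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq 2$. The basic problem of higher rank Brill--Noether theory is to decide how many sections a semistable bundle of given slope on $C$ can have. When all ranks are allowed, this asks for the function
$$\varphi_C(\mu):=\sup\left\{\frac{h^0(C;E)}{\rk E}\ :\ E \text{ semistable of slope }\mu\right\}$$
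for rational $0\leq\mu\leq 2g-2$. By Serre duality it is enough to take $\mu\leq g-1$, and we will write
$$\mu=\theta(g-1).$$
Here we bound $\varphi_C$ for a very general curve, meaning one outside a countable union of proper closed subvarieties of $\M_g$.

The problem goes back to the work of Brambila-Paz, Grzegorczyk and Newstead \cite{BGN} in 1997. Their paper contains the higher rank Clifford theorem $\varphi_C(\mu)\leq 1+\mu/2$, and together with Mercat's \cite{Me} it settles the range $\mu<2$. In 2018 Feyzbakhsh and Li \cite[Theorem 1.1]{FL} used wall-crossing on a K3 surface of Picard rank one to show that the smooth curves in its primitive linear system satisfy
\begin{equation}\label{fl}
\varphi_C(\mu)\leq 1+\frac{\theta^2}{4}\,g+\frac1g \qquad (0\leq\theta\leq1).
\end{equation}
By semicontinuity \eqref{fl} holds on a very general curve as well. For large $g$ and fixed $0<\theta<1$ both bounds are linear in $g$. More recently, upper semicontinuous versions of $\varphi_C$ have entered the construction of stability conditions on coherent systems (see \cite[\S 3]{Vi}) and on Calabi--Yau threefolds \cite{FKLR}.

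Our main result replaces the linear growth by a fractional power.

\begin{theorem}\label{mainth}
There is an absolute constant $c$ with the following property. If $C$ is a very general curve of genus $g\geq2$ and $E$ is a semistable bundle on $C$ of any rank and of slope $0\leq\mu\leq g-1$, then
\begin{equation}\label{mainf}
h^0(C;E)\leq c\,\rk(E)\,g^{\mu/(g-1)}.
\end{equation}
If the rank is bounded, the same holds on a dense Zariski open subset of $\M_g$, with the same constant $c$.
\end{theorem}

For example, at slope $\frac34(g-1)$ the right-hand side of \eqref{fl} is about $9g/64$, whereas \eqref{mainf} gives $\varphi_C\leq c\,g^{3/4}$. Theorem~\ref{mainth} does not determine $\varphi_C$. We do not know whether the exponent is optimal, and at the middle slope $\mu=g-1$ the theorem gives nothing new.

The proof is analytic. A holomorphic section of a stable bundle of slope $\theta(g-1)$ is a vector-valued automorphic form of weight $\theta$ with a unitary multiplier, and for $\theta<1$ such forms are non-tempered. The idea of bounding non-tempered multiplicities by counting lattice points is due to Sarnak and Xue \cite{SX}. We apply it to all unitary multipliers at once, and find that the rank enters only as a factor. The count is then carried out on a Weil--Petersson random surface, using theorems of Monk \cite{Mo} and of Hide, Macera and Thomas \cite{HMT}. The use of the Laplace spectrum to restrict linear series is older: it is the method behind the gonality bound of Yang--Yau \cite{YY} and Li--Yau \cite{LY}.

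The paper is arranged as follows. Section~\ref{background} recalls projectively flat metrics, the Selberg transform and the two theorems on random surfaces. In Section~\ref{arbitrary} we attach a number $\nu(C)$ to every curve and prove \eqref{mainf} with $\nu(C)$ in place of $c$. In Section~\ref{random} we show that $\nu$ is bounded on a random surface. Theorem~\ref{mainth} is deduced in Section~\ref{general}, and Section~\ref{consequences} gives two consequences and discusses what is left open.

\section{Background}\label{background}

We give $C$ its metric of curvature $-1$, with area form $\omega$ and total area
$$V=4\pi(g-1).$$
On the unit disc $\D$ we use the metric $4|dz|^2/(1-|z|^2)^2$, whose area form we also call $\omega$. If $r=\dist(0,z)$, then
\begin{equation}\label{disc}
1-|z|^2=\cosh^{-2}(r/2).
\end{equation}
A ball of radius $r$ in $\D$ has area
$$A(r)=4\pi\sinh^2(r/2),\qquad \pi r^2\leq A(r)\leq \pi e^r.$$
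For each $x\in C$ we choose a uniformization $p_x:\D\to C$ with $p_x(0)=x$. The injectivity radius $\inj(x)$ is half the length of the shortest geodesic loop at $x$.

We use the theorem of Narasimhan and Seshadri \cite{NS} in the form given by Donaldson \cite{Do}. It says that a stable bundle $E$ of slope $\mu=\theta(g-1)$ has a Hermitian metric whose Chern connection has curvature
\begin{equation}\label{he}
iF=\frac{2\pi\mu}{V}\,\omega\cdot{\rm Id}_E=\frac{\theta}{2}\,\omega\cdot{\rm Id}_E.
\end{equation}
The trivial line bundle on $\D$ with the metric $(1-|z|^2)^{\theta}$ also has $iF=\frac\theta2\omega$. The tensor product of its dual with $p_x^*E$ is therefore flat and unitary, and so it is trivial. With $n=\rk E$ we obtain a holomorphic trivialization $p_x^*E\cong\calO_\D^n$ in which the metric reads
\begin{equation}\label{frame}
\langle a,b\rangle_z=(1-|z|^2)^{\theta}\,(a,b),\qquad a,b\in\C^n,
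\end{equation}
where $(\ ,\ )$ is the standard Hermitian product.

By a \emph{test function} we mean a bounded, measurable, compactly supported function $k:[0,\infty)\to[0,\infty)$. It defines a bounded symmetric kernel on $C\times C$,
$$P_k(x,y):=\sum_{z\in p_x^{-1}(y)}k(\dist(0,z)).$$
We put
$$\|P_k\|^2:=\int_{C}\int_C P_k(x,y)^2\,\omega(y)\,\omega(x),\qquad
\|k\|^2:=2\pi\int_0^\infty k(r)^2\sinh r\,dr.$$
Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of the Laplacian on functions on $C$. Write $\lambda_j=\frac14+t_j^2$ with $t_j\in[0,\infty)\cup i(0,\frac12]$. The integral operator with kernel $P_k$ acts on the $\lambda_j$-eigenspace by the scalar $h_k(t_j)$, where $h_k$ is the Selberg transform (see \cite[Chapter 9]{Bu}):
\begin{equation}\label{selberg}
h_k(t)=2\sqrt2\int_0^\infty k(r)\sinh r\int_0^r\frac{\cos(ts)}{\sqrt{\cosh r-\cosh s}}\,ds\,dr.
\end{equation}
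Computing its Hilbert--Schmidt norm in a basis of eigenfunctions gives
\begin{equation}\label{hs}
\|P_k\|^2=\sum_{j\geq0}h_k(t_j)^2.
\end{equation}

Finally we quote two results about a surface $C$ chosen at random from $\M_g$ with respect to the Weil--Petersson probability measure.

\begin{theorem}[Monk \cite{Mo}]\label{monk}
There is a constant $b$ such that, with probability tending to $1$ as $g\to\infty$,
\begin{equation}\label{thick}
\min_{x\in C}\inj(x)\geq g^{-1/24}
\quad\text{and}\quad
\area\left\{x\in C:\inj(x)<\tfrac16\log g\right\}\leq b\,g^{-1/3}\,V.
\end{equation}
\end{theorem}

The first inequality in \eqref{thick} comes from Mirzakhani's estimate for the systole \cite{Mi}.

\begin{theorem}[Hide--Macera--Thomas \cite{HMT}]\label{gap}
There is a constant $\kappa>0$ such that $\lambda_1\geq\frac14-g^{-\kappa}$ with probability tending to $1$ as $g\to\infty$.
\end{theorem}

This sharpens the theorem of Anantharaman and Monk \cite{AM} that $\lambda_1\geq\frac14-o(1)$.

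\section{Estimate for an arbitrary curve}\label{arbitrary}

From now on $R$ is the radius defined by
\begin{equation}\label{radius}
\cosh^2(R/2)=g.
\end{equation}
Equivalently $A(R)=V$, or $\cosh R=2g-1$. In particular $1<R<\log(4g)$.

\begin{definition}
For $x,y\in C$ let $N(x,y)$ be the number of geodesic arcs of length at most $R$ from $x$ to $y$. We set
$$\nu(C):=\frac1{V^2}\int_C\int_C N(x,y)^2\,\omega(y)\,\omega(x).$$
\end{definition}

Thus $N=P_k$, where $k$ is the indicator function of $[0,R]$. By the choice of $R$ the mean value of $N$ is $1$, and so $\nu(C)\geq1$.

\begin{proposition}\label{anycurve}
On any curve $C$ of genus $g\geq2$, every semistable bundle $E$ of slope $\theta(g-1)\geq0$ satisfies
$$h^0(C;E)\leq\nu(C)\,\rk(E)\,g^{\theta}.$$
\end{proposition}

\begin{proof}
The Jordan--H\"older factors of $E$ are stable of the same slope, and $h^0$ is subadditive in extensions. So we may assume that $E$ is stable of rank $n$, and give it the metric \eqref{he}. Let $s_1,\dots,s_h$ be an $L^2$-orthonormal basis of $H^0(C;E)$.

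Fix $x\in C$ and a unit vector $v\in E_x$. In the trivialization \eqref{frame} we regard $v$ as a unit vector of $\C^n$. Then
$$e_v(z):=(1-|z|^2)^{-\theta/2}\,v$$
is a vector of length one in $(p_x^*E)_z=E_{p_x(z)}$. Let $B\subset\D$ be the closed ball of radius $R$ about $0$, and define a bounded measurable section of $E$ by
$$\sigma_v(y):=\sum_{z\in p_x^{-1}(y)\cap B}e_v(z)\in E_y.$$
This is a sum of $N(x,y)$ unit vectors, so
\begin{equation}\label{triangle}
\|\sigma_v\|_{L^2}^2\leq\int_C N(x,y)^2\,\omega(y).
\end{equation}

Let $s\in H^0(C;E)$, and let $f:\D\to\C^n$ be the holomorphic function representing $p_x^*s$. Unfolding the integral, and applying the mean value property of $f$ on each circle about $0$, we find
\begin{equation}\label{reproduce}
\langle s,\sigma_v\rangle_{L^2}=\int_B(1-|z|^2)^{\theta/2}\,(f(z),v)\,\omega=m\,(f(0),v)=m\,\langle s(x),v\rangle,
\end{equation}
where
$$m:=\int_B(1-|z|^2)^{\theta/2}\,\omega.$$
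By \eqref{disc} and \eqref{radius} we have $1-|z|^2\geq 1/g$ on $B$. Since $\theta\geq0$ and $B$ has area $V$, it follows that
\begin{equation}\label{mass}
m\geq Vg^{-\theta/2}.
\end{equation}

Bessel's inequality, together with \eqref{reproduce} and \eqref{triangle}, gives
$$m^2\sum_{i=1}^h|\langle s_i(x),v\rangle|^2\leq\int_C N(x,y)^2\,\omega(y).$$
Letting $v$ run through an orthonormal basis of $E_x$ we get
$$m^2\sum_{i=1}^h|s_i(x)|^2\leq n\int_C N(x,y)^2\,\omega(y).$$
Integration over $x$ yields $m^2h\leq nV^2\nu(C)$, and \eqref{mass} finishes the proof.
\end{proof}

\begin{remark}
The holonomy of $E$ is discarded in \eqref{triangle}, which is why one number serves for all bundles of all ranks. This number can be large. On a hyperelliptic curve of odd genus the $\frac{g-1}2$-th power of the $g^1_2$ has $\theta=1$ and gives no information. But its $j$-th power with $j=\lfloor g/\log g\rfloor$ has $j+1$ sections and bounded $g^\theta$, so there $\nu(C)$ is at least a constant multiple of $g/\log g$.
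\end{remark}

\section{Estimate for a random surface}\label{random}

The aim of this section is the following bound.

\begin{proposition}\label{nubound}
There are absolute constants $g_0$ and $c_0$ such that the following holds. Suppose that $C$ has genus $g\geq g_0$, satisfies \eqref{thick}, and has $\lambda_1\geq\frac14-\eta^2$ for some $0\leq\eta\leq\frac12$. Then
$$\nu(C)\leq c_0\,g^{2\eta}.$$
\end{proposition}

We will compute $\nu(C)$ from \eqref{hs}. For this we need to count the eigenvalues and to bound the Selberg transform of the ball. Throughout the section $C$ satisfies \eqref{thick}, and we write
$$L_0:=\tfrac16\log g,\qquad \delta:=g^{-1/24}.$$
We choose $g_0$ so that $L_0\geq1$ and $3b\,g^{-1/12}\leq1$ for all $g\geq g_0$.

\begin{lemma}\label{short}
If the test function $k$ is supported in $[0,L_0]$, then $\|P_k\|^2\leq 2V\|k\|^2$.
\end{lemma}

\begin{proof}
Let $M(x)$ be the largest number of points of a fibre of $p_x$ in the open ball of radius $L_0$ about $0$. By the Cauchy--Schwarz inequality and unfolding,
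$$\int_CP_k(x,y)^2\,\omega(y)\leq M(x)\int_C\sum_{z\in p_x^{-1}(y)}k(\dist(0,z))^2\,\omega(y)=M(x)\,\|k\|^2.$$
If $\inj(x)\geq L_0$, then $M(x)=1$. For any $x$, distinct points of a fibre are at distance at least $2\delta$, so the open balls of radius $\delta$ around them are disjoint. Hence
$$M(x)\leq\frac{A(L_0+\delta)}{A(\delta)}\leq e^{L_0+1}\delta^{-2}\leq 3g^{1/4}.$$
Now \eqref{thick} gives $\int_CM\,\omega\leq V+3g^{1/4}\cdot b\,g^{-1/3}V\leq2V$.
\end{proof}

For $T>0$ we let
$$\calN(T):=\#\left\{j\geq0:\lambda_j\leq\tfrac14+T^2\right\}.$$
This includes all $j$ for which $t_j$ is imaginary.

\begin{lemma}\label{count}
For $T\geq1/L_0$ we have $\calN(T)\leq 32\pi V\min(T^3,T^2)$.
\end{lemma}

\begin{proof}
Put $L=1/T\leq L_0$. Let $k(r)=1/\cosh(r/2)$ for $r\leq L$, and $k(r)=0$ otherwise. Then
$$\|k\|^2=4\pi\int_0^L\tanh(r/2)\,dr\leq4\pi\min(L,L^2).$$
Suppose that $\lambda_j\leq\frac14+T^2$. For $0\leq s\leq L$ we have $\cos(t_js)\geq\frac12$, whether $t_j$ is real or imaginary. We also have $\cosh r-\cosh s\leq2\sinh^2(r/2)$. Thus \eqref{selberg} gives
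$$h_k(t_j)\geq\int_0^Lk(r)\,\frac{r\sinh r}{\sinh(r/2)}\,dr=\int_0^L2r\,dr=L^2.$$
By \eqref{hs} and Lemma~\ref{short},
$$\calN(T)\,L^4\leq 2V\|k\|^2\leq8\pi V\min(L,L^2),$$
which implies the lemma.
\end{proof}

Let $h$ now denote the Selberg transform of the indicator function of $[0,R]$. Exchanging the order of integration in \eqref{selberg} we obtain
\begin{equation}\label{ball}
h(t)=4\sqrt2\int_0^Ra(s)\cos(ts)\,ds,\qquad a(s):=\sqrt{\cosh R-\cosh s}.
\end{equation}

\begin{lemma}\label{transform}
We have
\begin{enumerate}
\item[\rm(i)] $|h(t)|\leq16R\,g^{1/2+\eta}$ if $|{\rm Im}\,t|\leq\eta\leq\frac12$,
\item[\rm(ii)] $|h(t)|\leq8\,g^{1/2}\,t^{-1}$ if $t>0$,
\item[\rm(iii)] $|h(t)|\leq24\,g^{1/2}\,t^{-3/2}$ if $t\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $a$ decreases from $a(0)\leq\sqrt{2g}$ to $a(R)=0$. In case (i) we have $|\cos(ts)|\leq e^{\eta R}\leq(4g)^\eta\leq2g^\eta$ on $[0,R]$, and the bound follows from \eqref{ball}.

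For $t>0$ integration by parts gives
$$h(t)=\frac{4\sqrt2}{t}\int_0^Rw(s)\sin(ts)\,ds,\qquad w(s):=-a'(s)=\frac{\sinh s}{2a(s)}.$$
Here $w$ is non-negative and increasing on $[0,R)$, and its integral is $a(0)$. This proves (ii).

For (iii) we split the last integral at $s_0:=R-1/t>0$. The part over $[s_0,R]$ is at most $\int_{s_0}^Rw=a(s_0)$ in absolute value. For the other part, the second mean value theorem and the monotonicity of $w$ give
$$\left|\int_0^{s_0}w(s)\sin(ts)\,ds\right|\leq\frac{2w(s_0)}{t}\leq2\int_{s_0}^Rw(s)\,ds=2a(s_0).$$
Finally $a(s_0)^2\leq t^{-1}\sinh R\leq2g/t$. Altogether $|h(t)|\leq4\sqrt2\,t^{-1}\cdot3\sqrt{2g/t}$, as claimed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nubound}]
The operator with kernel $N$ multiplies constant functions by $A(R)=V$, so $h(t_0)=V$. By \eqref{hs},
\begin{equation}\label{nusum}
\nu(C)=1+\frac1{V^2}\sum_{j\geq1}h(t_j)^2.
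\end{equation}
We divide the sum into three ranges. All implied constants below are absolute.

First consider the $j\geq1$ with $\lambda_j\leq\frac14+L_0^{-2}$. They satisfy $|{\rm Im}\,t_j|\leq\eta$ by the assumption on $\lambda_1$. Since $R=O(L_0)$, Lemma~\ref{count} and Lemma~\ref{transform}(i) show that they contribute
$$O\left(VL_0^{-3}\cdot R^2g^{1+2\eta}\right)=O\left(Vg^{1+2\eta}\right).$$

Every other $t_j$ is real and larger than $1/L_0$. It lies in a unique interval $(T/2,T]$ with $T=2^\ell$, $\ell\in\Z$, and then $T>1/L_0$. If $T\leq1$, Lemma~\ref{count} and Lemma~\ref{transform}(ii) bound the contribution of this interval by
$$O\left(VT^3\cdot gT^{-2}\right)=O(VgT).$$
If $T\geq2$, Lemma~\ref{count} and Lemma~\ref{transform}(iii) bound it by
$$O\left(VT^2\cdot gT^{-3}\right)=O(Vg/T).$$
Both geometric series converge, so these two ranges together contribute $O(Vg)$.

As $g\leq V$, formula \eqref{nusum} now gives $\nu(C)=O(g^{2\eta})$.
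\end{proof}

\begin{corollary}\label{typical}
A Weil--Petersson random curve of genus $g$ satisfies $\nu(C)\leq2c_0$ with probability tending to $1$ as $g\to\infty$.
\end{corollary}

\begin{proof}
By Theorems~\ref{monk} and~\ref{gap}, Proposition~\ref{nubound} applies with $\eta=g^{-\kappa/2}$ with probability tending to $1$. For this value $g^{2\eta}\to1$.
\end{proof}

\section{The bound for a very general curve}\label{general}

To pass from one curve to a very general one we use the following standard fact.

\begin{lemma}\label{closed}
For integers $n\geq1$, $d$ and $h$, let $Z(n,d,h)\subset\M_g$ be the set of curves which carry a semistable bundle of rank $n$ and degree $d$ with at least $h$ independent sections. Then $Z(n,d,h)$ is Zariski closed.
\end{lemma}

\begin{proof}
Using a level structure, choose a finite surjection $S\to\M_g$ induced by a smooth family of curves over $S$. It is enough to show that the preimage $Z\subset S$ of $Z(n,d,h)$ is closed. Semistable bundles of rank $n$ and degree $d$ on the fibres form a bounded family. They are parametrized by an open subset of a relative Quot scheme, in which the condition $h^0\geq h$ is closed. So $Z$ is constructible by Chevalley's theorem.

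By Langton's theorem \cite{La} (see also \cite[\S 2.B]{HL}), a semistable bundle on the generic fibre of a smooth projective curve over a discrete valuation ring extends to a bundle with semistable special fibre. The dimension of $H^0$ cannot drop in the limit. Hence $Z$ is stable under specialization, and therefore closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainth}]
By Corollary~\ref{typical} there is a $g_1$ such that in every genus $g\geq g_1$ some curve $C_0$ has $\nu(C_0)\leq2c_0$. We take $c:=\max(2c_0,g_1)$.

If $g<g_1$, then \eqref{mainf} holds on every curve, because Clifford's theorem \cite[Theorem 2.1]{BGN} gives $h^0(C;E)/\rk(E)\leq1+\mu/2\leq g\leq c$.

Let $g\geq g_1$, and consider the triples $(n,d,h)$ with
$$0\leq d\leq n(g-1),\qquad h=\left\lfloor c\,n\,g^{d/(n(g-1))}\right\rfloor+1.$$
By Proposition~\ref{anycurve} the curve $C_0$ lies in none of the corresponding sets $Z(n,d,h)$. By Lemma~\ref{closed} they are therefore proper closed subsets of the irreducible variety $\M_g$, and \eqref{mainf} holds outside their union. There are countably many such triples, and finitely many if $n$ is bounded. This proves both statements.
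\end{proof}

\begin{remark}
Theorem~\ref{gap} is used only to make the constant independent of $g$. With the estimate $\lambda_1\geq\frac14-o(1)$ of \cite{AM} in its place, Proposition~\ref{nubound} and the argument above give $h^0(C;E)\leq\rk(E)\,g^{\theta+o(1)}$, uniformly in $E$.
\end{remark}

\section{Consequences}\label{consequences}

By Serre duality Theorem~\ref{mainth} can be stated for all slopes. In this form it says that the excess of $h^0$ over the value forced by Riemann--Roch decays exponentially with the distance from the middle slope.

\begin{corollary}\label{allslopes}
On a very general curve of genus $g$, every semistable bundle $E$ of rank $n$ satisfies
$$\min\left(h^0(C;E),h^1(C;E)\right)\leq c\,n\,g^{\,1-\frac{|\chi(E)|}{n(g-1)}}.$$
\end{corollary}

\begin{proof}
Replacing $E$ by $E^\vee\otimes K_C$ if necessary, we may assume $\chi(E)\leq0$. The exponent is then $\mu/(g-1)$. If $\mu<0$ there are no sections, and otherwise we apply \eqref{mainf}.
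\end{proof}

Since $c$ does not depend on the rank, we may apply this to bundles whose rank is exponential in $g$, such as those which compute syzygies. Let $L$ be a line bundle of degree $d\geq2g+1$. It embeds $C$ in $\mathbb P^r$ with $r=d-g$. We write $K_{p,2}(C,L)$ for its Koszul cohomology groups of weight two.

\begin{corollary}\label{koszul}
Let $C$ be very general and let $L$ be any line bundle of degree $d\geq2g+1$ on $C$. Put $\mu_p:=d(r-p-1)/r$. For all $p\geq0$ with $\mu_p\geq g-1$ we have
$$\dim K_{p,2}(C,L)\leq c\binom{r}{p+1}\,g^{\,2-\mu_p/(g-1)}.$$
\end{corollary}

\begin{proof}
The kernel $M_L$ of $H^0(C;L)\otimes\calO_C\to L$ has rank $r$ and degree $-d$, and it is stable by \cite{EL}. As we work in characteristic zero, $E:=\Lambda^{p+1}M_L\otimes L$ is semistable. It has rank $\binom r{p+1}$ and slope $\mu_p$. Since $H^1(C;L)=0$, we have $K_{p,2}(C,L)\cong H^1(C;E)$. The assumption on $\mu_p$ means that $\chi(E)\geq0$, so Corollary~\ref{allslopes} bounds $h^1(C;E)$ as stated.
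\end{proof}

\begin{remark}
For fixed $\theta<1$ and large $g$, the classical Brill--Noether theorem says that the largest number of sections of a line bundle of degree about $\theta(g-1)$ on a general curve is roughly $1/(1-\theta)$. So a wide gap remains between \eqref{mainf} and what happens in rank one. We do not know whether $\varphi_C(\theta(g-1))$ really grows like a power of $g$ on a very general curve for some $\theta<1$.
\end{remark}

\end{document}
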